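\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{re}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\partial}

\begin{document}
\title[Isoperimetry for $C^0$-asymptotically flat manifolds]
{Isoperimetry and mass for continuous asymptotically flat metrics with no decay rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

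\begin{abstract}
Let $(M^n,g)$, $n\geq3$, be a manifold whose metric is merely continuous and tends to the Euclidean metric at infinity, at no prescribed rate. Suppose that near infinity the scalar curvature is, in a weak sense, nonnegative or has rapidly decaying negative part. We show that if the isoperimetric mass is positive and finite, then isoperimetric regions exist for all large volumes and are asymptotic to centered coordinate balls. We identify the isoperimetric mass with the positive part of the limit of the total scalar curvature along a Ricci flow and, under the sharp decay rate, with the positive part of the $C^0$ ADM mass. The proof compares isoperimetric deficits at different times of the flow.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a connected manifold of dimension $n\geq 3$ with compact, possibly empty, boundary, and let $g$ be a continuous Riemannian metric on $M$. We call $(M,g)$ \emph{$C^0$-asymptotically flat} if the complement of a compact set carries a chart onto the exterior of a ball in $\R^n$ in which
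\begin{equation}\label{AF}
g_{ij}=\delta_{ij}+\sigma_{ij},\qquad \sigma_{ij}(x)\to0\quad\text{as}\quad|x|\to\infty .
\end{equation}
The classical theory asks for much more: $g$ is smooth, its scalar curvature is integrable, and $|x|^{k}|\p^k\sigma|=O(|x|^{-\tau})$ for $k\le2$ and some $\tau>\frac{n-2}{2}$. We then say that $(M,g)$ is asymptotically flat at rate $\tau$. In this case the ADM mass \cite{ADM,Bartnik}
\[
m_{ADM}=\lim_{\rho\to\infty}\frac{1}{2(n-1)\omega\rho}\int_{\{|x|=\rho\}}(\p_ig_{ij}-\p_jg_{ii})x^j
\]
is well defined. Here and below $\omega$ is the area of the unit sphere in $\R^n$.

We extend the coordinates $x$ from a neighborhood of infinity to a smooth map $M\to\R^n$. We write $B_r(a)$ both for a Euclidean ball and for its preimage, and $B_r=B_r(0)$. A \emph{region} is a bounded set $\Omega$ of finite perimeter, taken up to null sets. Its volume is $|\Omega|$ and its perimeter in the interior of $M$ is $|\p\Omega|$. The isoperimetric profile is
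\[
A(V)=\inf\{|\p\Omega|:\ \Omega\subset M\text{ is a region with }|\Omega|=V\},
\]
and regions attaining the infimum are called isoperimetric. We relate $V$ and $\lambda$ by $V=\frac{\omega}{n}\lambda^n$, so that the Euclidean profile is $A_E(V)=\omega\lambda^{n-1}$.

Huisken and Yau \cite{HY} discovered that an end asymptotic to Schwarzschild with positive mass has a canonical foliation by stable constant mean curvature spheres. Nerz \cite{Nerz} obtained the foliation at the optimal rate, and Eichmair and Koerber \cite{EK1} in all dimensions. That the leaves solve the isoperimetric problem was shown by Bray \cite{Bray} for Schwarzschild, and by Eichmair and Metzger \cite{EM} for metrics asymptotic to Schwarzschild. For general asymptotics, Chodosh, Eichmair, Shi and Yu \cite{CESY} (for $R\geq0$) and Yu \cite{Yu} proved the following.

\begin{thm}[\cite{CESY,Yu}]\label{known}
Let $(M^3,g)$ be asymptotically flat at rate $\tau>\frac12$ with $m_{ADM}>0$. Assume that $R\geq0$ or $R=O(|x|^{-\frac52-\tau})$. Then the isoperimetric region of each large volume is unique and is bounded by a leaf of the canonical foliation.
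\end{thm}

The main work in both proofs is to show that large isoperimetric regions are \emph{centered}. Uniqueness then follows from \cite{Nerz}. For $4\le n\le 7$, $R\geq0$ and $\tau>n-3$, Eichmair and Koerber \cite{EK2} took a step in this direction by showing that the boundaries of these regions diverge.

The isoperimetric problem involves no derivative of the metric. For this reason Huisken \cite{Huisken} proposed to use it to define the mass under the sole assumption \eqref{AF}.

\begin{defn}[Huisken]
For a region $\Omega$ with $|\p\Omega|=\omega\varrho^{n-1}$, set
\[
m_{iso}(\Omega)=\frac{2}{\omega\varrho^2}\Big(|\Omega|-\frac\omega n\varrho^n\Big).
\]
The isoperimetric mass is $m_{iso}(M,g)=\sup\limsup_{i\to\infty} m_{iso}(\Omega_i)$, where the supremum is over all exhaustions $\{\Omega_i\}$ of $M$ by regions.
\end{defn}

One has $m_{iso}=m_{ADM}$ for asymptotically flat $3$-manifolds with $R\geq0$ and empty or minimal boundary \cite{FST,JL,CESY,BFM}, and also in the setting of Theorem \ref{known} \cite{Yu}. On the other hand, $m_{iso}$ is never negative \cite{JLU}.

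Much less is known in the generality for which the definition was made. Antonelli, Fogagnolo, Nardulli and Pozzetta \cite{AFNP} considered continuous $3$-metrics whose scalar curvature is nonnegative in the sense of approximation. They found isoperimetric regions along some sequence of volumes tending to infinity. They asked about existence for every volume, and about analogues of Theorem \ref{known}.

For continuous metrics with $\sigma=O(|x|^{-\tau})$, $\tau>\frac{n-2}2$, versions of the ADM mass were introduced by Burkhardt-Guim \cite{BG2} and, for $n=3$, by Mazurowski and Yao \cite{MY}. Benatti and Fogagnolo \cite{BF} proved that for \emph{smooth} $3$-metrics with $R\geq0$ the second of these equals $m_{iso}$, and so does the first if $\tau>\frac23$. They asked whether the equivalence persists for all $\tau>\frac12$ and for continuous metrics; see also \cite[Question 1]{BG2}.

We work under \eqref{AF} and the following curvature condition.
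\begin{itemize}
\item[(R)] There are $q>n$ and $C_0\geq0$ such that, outside a compact set, $g$ is the locally uniform limit of smooth metrics $g_j$ with $R(g_j)\geq-C_0|x|^{-q}-\epsilon_j$, where $\epsilon_j\to0$.
\end{itemize}
This covers the condition of \cite{AFNP} and both alternatives in Theorem \ref{known}. Our main result needs no decay rate, no regularity beyond continuity, and no restriction on the dimension.

\begin{thm}\label{mainthm}
Let $(M^n,g)$, $n\geq3$, be $C^0$-asymptotically flat and satisfy {\rm(R)}. Suppose that $0<m_{iso}(M,g)<\infty$. Then there is an isoperimetric region of every sufficiently large volume $V$. As $V\to\infty$, all such regions $\Omega_V$ satisfy
\[
B_{(1-o(1))\lambda}\subset\Omega_V\subset B_{(1+o(1))\lambda},
\]
and
\[
A(V)=\omega\lambda^{n-1}-\frac{n-1}{2}\,\omega\, m_{iso}(M,g)\,\lambda+o(\lambda).
\]
\end{thm}

\begin{re}
Neither bound on $m_{iso}$ can be dropped; see Remark \ref{sharp}. The theorem implies that large isoperimetric regions exhaust $M$, and that they are nested once their volumes differ by a fixed factor. We do not prove that they are unique in this generality.
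\end{re}

The proof computes the isoperimetric mass. Discard a large compact part of $M$, and fill in the end to obtain a metric on $\R^n$ which is uniformly close to the Euclidean one. This metric generates a Ricci flow $g(t)$, $t>0$; see Section \ref{sec:flow}.

\begin{thm}\label{thm:mass}
Let $(M^n,g)$ be $C^0$-asymptotically flat and satisfy {\rm(R)}. Then
\begin{equation}\label{def:m}
m=\lim_{t\to\infty}\frac1{2(n-1)\omega}\int_{\R^n}R_{g(t)}\,dV_{g(t)}
\end{equation}
exists in $(-\infty,+\infty]$, and
\[
m_{iso}(M,g)=\max\{m,0\}.
\]
If $m_{iso}(M,g)<\infty$, then $\sup|\Rm_{g(t)}|=o(t^{-\frac{n+2}4})$ as $t\to\infty$.
\end{thm}

The last assertion says that $g(\lambda^2)$ is flat on balls of radius $\lambda$ up to a relative error $o(\lambda^{-\frac{n-2}{2}})$. In this sense the critical rate of the classical theory is a consequence of finite isoperimetric mass.

If this rate holds in the given chart, we recover the ADM mass. Let $\chi_\lambda$ be smooth functions with $0\le\chi_\lambda\le1$, equal to $1$ on $B_{\lambda/2}$, supported in $B_{2\lambda}$, and with $|\p^k\chi_\lambda|\le C\lambda^{-k}$ for $k\le4$. Set
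\[
m(\lambda)=\frac1{2(n-1)\omega}\int\big(\sigma_{ij}\,\p_i\p_j\chi_\lambda-\sigma_{ii}\,\p_j\p_j\chi_\lambda\big)\,dx .
\]
If $g$ is smooth and $\chi_\lambda$ is radially decreasing, this is an average of ADM integrals.

\begin{thm}\label{thm:ADM}
Assume in addition that $\sigma=o(|x|^{-\frac{n-2}2})$. Then $\limsup_{\lambda\to\infty}m(\lambda)=m$, and $m(\lambda)$ converges if $m<\infty$. In particular,
\[
m_{iso}(M,g)=\max\Big\{\limsup_{\lambda\to\infty}m(\lambda),\,0\Big\}.
\]
\end{thm}

\begin{re}
Up to normalization, the masses of \cite{MY} and \cite{BG2} are limits of $m(\lambda)$. In \cite{MY}, $\chi_\lambda$ is the dilate of a fixed radial function. In \cite{BG2}, the weight is first evolved by a heat equation for a time which is a negative power of $\lambda$. The resulting tails decay faster than any power of $\lambda$ and may be cut off. So under (R) the two masses agree for $n=3$ and every $\tau>\frac12$, and each equals $m_{iso}$ whenever it is nonnegative, as it is in the positive mass theorems of \cite{MY,BG3}. This answers the question of \cite{BF} for these masses.
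\end{re}

The mass enters the area at order $\lambda$, while \eqref{AF} controls areas only up to $o(\lambda^{n-1})$. Following the idea of \cite{Yu}, we replace the interior of $M$ by a fill-in and deform the result. Our deformation is the Ricci flow, and we use neither the positive mass theorem nor the Hawking mass. The central estimate says that, when $m<\infty$, flowing up to time $\delta^2\lambda^2$ changes the least area of nearly round regions of radius $\lambda$ by only $O(\delta\lambda)$. The area of a fixed hypersurface evolves essentially by the integral of $G(\nu,\nu)$, where $G$ is the Einstein tensor. Since $G$ is divergence free, this integral is controlled by the tilt of the normal $\nu$ against a radial field. We absorb the tilt by adding it to the area with a weight that depends on time. The same estimate, together with Perelman's entropy, shows that $m_{iso}<\infty$ forces $m<\infty$.

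Several ingredients come from earlier work. The Ricci flow of continuous metrics was developed in \cite{Simon,SSS,KL}, and applied to scalar curvature and mass in \cite{Bamler,BG1,BG2,BG3}. Li \cite{Li} proved that \eqref{def:m} gives $m_{ADM}$ for immortal asymptotically flat flows with $R\geq0$. Hamilton \cite{Hamilton} studied isoperimetric ratios along the flow on surfaces. The passage from isoperimetry to entropy is due to Perelman \cite[\S10]{Perelman}. The expansion in Lemma \ref{expansion} is closely related to those in \cite{FST,EK1}.

In Section \ref{sec:flow} we construct the flow and study its scalar curvature. Section \ref{sec:deficit} compares isoperimetric deficits along the flow. In Section \ref{sec:finite} we show that $m$ is finite if $m_{iso}$ is. The theorems are proved in Section \ref{sec:proof}.

\section{Filling in and flowing the metric}\label{sec:flow}
From now on $(M,g)$ is $C^0$-asymptotically flat and satisfies (R). We write $g_E$ for the Euclidean metric. Positive constants denoted by $c$ depend only on $n$, while $C$ may also depend on $(M,g)$ and the fill-in. The number $\varepsilon=\varepsilon(n)>0$ is small and will be decreased finitely many times.

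Cutting off $\sigma$ far out, we obtain $r_0>1$ and a continuous metric $\hat g$ on $\R^n$ with $|\hat g-g_E|<\varepsilon$, such that $\hat g=g$ outside $B_{r_0}$ and (R) holds there. By Koch and Lamm \cite[Theorem 4.3]{KL}, the Ricci--DeTurck flow with background $g_E$ and initial metric $\hat g$ has a smooth solution $g_t=g_E+h$ for all $t>0$. It satisfies
\begin{equation}\label{RDT}
\p_th=g^{ij}\p_i\p_jh+g^{-1}*g^{-1}*\p h*\p h,\qquad |\p^kh|\le c_k\varepsilon t^{-k/2}\quad(k\geq0),
\end{equation}
and it depends continuously on the initial metric in the supremum norm, uniformly in $t$. Approximating $\hat g$ by smooth compactly supported perturbations of $g_E$, we see that $g_t\to\hat g$ uniformly as $t\to0$.

By \eqref{RDT}, each of $h$, $\Ric$ and $\Rm$ solves a homogeneous linear parabolic system whose coefficients are bounded, with all derivatives, at the scale $\sqrt t$. We use the interior estimates for such systems freely.

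\begin{lm}\label{flat}
For every $k\geq0$, $t^{k/2}\sup|\p^kh|\to0$ as $t\to\infty$. If $\sigma=O(|x|^{-1/2})$, this quantity is $O(t^{-1/16})$.
\end{lm}
\begin{proof}
We use a barrier argument, as in \cite{SSS,BG3}. For small $\varepsilon$, $|h|^2$ is a subsolution of $\p_t-g^{ij}\p_i\p_j$. With $Q=1+t+|x|^2$ we have
\[
(\p_t-g^{ij}\p_i\p_j)Q^{-1/8}\geq\tfrac18Q^{-9/8}\big(2n-\tfrac{11}2-c\varepsilon\big)>0.
\]
Hence $|h|^2\le\kappa+C_\kappa Q^{-1/8}$ for every $\kappa>0$, and we may take $\kappa=0$ in the second case. Interior estimates give the bounds for the derivatives.
\end{proof}

There are diffeomorphisms $x_t$ of $\R^n$, with $x_1=\mathrm{id}$, such that $g(t)=x_t^*g_t$ is a Ricci flow and $\p_tx_t=\Delta_{g(t)}x_t$. We work with $g(t)$ and regard $x=x_t$ as a chart depending on time. Coordinate balls at time $t$ refer to $x_t$. By \eqref{RDT},
\begin{equation}\label{gauge}
|\Rm|\le\frac{c\varepsilon}t,\qquad|\Delta x|\le\frac{c\varepsilon}{\sqrt t},\qquad |x_t-x_s|\le\frac{\sqrt t}{10}\quad(0<s\le t).
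\end{equation}
For a function $\varphi(x,t)$ with partial derivatives $\varphi_t,\varphi_i,\varphi_{ij}$, we have
\begin{equation}\label{operators}
(\p_t-\Delta)\varphi=\varphi_t-g^{ij}\varphi_{ij},\qquad
(\p_t+\Delta)\varphi=\varphi_t+g^{ij}\varphi_{ij}+2\varphi_i\Delta x^i .
\end{equation}
Since $(\p_t-\Delta)R=2|\Ric|^2$, every $\varphi$ with compact support satisfies
\begin{equation}\label{evolR}
\frac d{dt}\int R\varphi=\int(2|\Ric|^2-R^2)\varphi+\int R\,(\p_t+\Delta)\varphi .
\end{equation}

Let $\psi$ be the bounded solution of $(\p_t-\Delta)\psi=0$ for $t\geq1$ with $\psi=(1+|x|^2)^{-q/2}$ at $t=1$.

\begin{lm}\label{negative}
There is $r_1>r_0$ such that $R\geq-C|x|^{-q}$ for $|x|\geq r_1$ and $t\le1$. For $t\geq1$,
\[
R\geq-C\psi,\qquad\int\psi\le C,\qquad\psi\le Ct^{-n/2}.
\]
\end{lm}
\begin{proof}
By (R), $\hat g$ is the uniform limit of smooth metrics $\hat g_j$, Euclidean outside compact sets, with $R(\hat g_j)\geq-C_0|x|^{-q}-1/j$ on $\{r_0+1\le|x|\le j\}$. Let $R_j$ be the scalar curvature of the flow of $\hat g_j$. Put
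\[
d=|x|-r_0-1-\Lambda\sqrt t,\qquad d_j=j-|x|-\Lambda\sqrt t .
\]
If $\Lambda=\Lambda(n,q)$ is large, \eqref{operators} shows that $d^{-q}$ and $d_j^{-q}$ are supersolutions of the heat equation on $\{d>\sqrt t,\ d_j>\sqrt t,\ t\le1\}$. On the lateral boundary of this set their sum is at least $1/t$, while $|R_j|\le c\varepsilon/t$. The maximum principle gives $R_j\geq-C(d^{-q}+d_j^{-q})-1/j$ on this set. Letting $j\to\infty$ proves the first claim.

It follows that $R\geq-C\psi$ at $t=1$, and hence for $t\geq1$. From $\frac d{dt}\int\psi=-\int R\psi$ and \eqref{gauge} we get $\int\psi\le Ct^{c\varepsilon}$. Interior estimates then give $\psi\le Ct^{-n/2+c\varepsilon}$, which is integrable in time. Since $\frac d{dt}\int\psi\le C\sup\psi\int\psi$, we conclude that $\int\psi\le C$, and so $\psi\le Ct^{-n/2}$.
\end{proof}

The next lemma shows that the scalar curvature at a late time controls the Ricci curvature at all earlier times. Let $r_2=r_1+5$. Put $U_t=\R^n$ for $t\geq1$ and $U_t=\R^n\setminus B_{r_2}$ for $t<1$. Define
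\[
\cE(\rho,T)=1+\int_{B_\rho}|R|\,dV_{g(T)},\qquad
\Theta(z,t)=\sup_{B_{\sqrt t}(z)}\big(|R|+t|\Ric|^2+t^2|\nabla\Ric|^2\big)(\cdot,t).
\]

\begin{lm}\label{backward}
There is $L_0$ such that, for $T\geq1$, $\rho\geq L_0\sqrt T$ and $0<t\le T$,
\[
\int_{B_\rho\cap U_t}\Theta(z,t)\,dz\le C\exp\Big(\int_t^T\sup|R|\Big)\cE(2\rho,T)\le C\Big(\frac Tt\Big)^{c\varepsilon}\cE(2\rho,T).
\]
\end{lm}
\begin{proof}
Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$ and $\zeta''\geq-c\zeta$. The last condition holds if $\zeta$ is positive on $(0,\infty)$ and convex near $0$. Set
\[
\varphi_1=\zeta\Big(6-\frac{4(|x|-\Lambda\sqrt t)}{\rho}\Big),\qquad\varphi_2=\zeta(|x|+\sqrt t-r_1-1)\,\varphi_1 ,
\]
where $\Lambda=\Lambda(n)$ is large and $L_0\geq2\Lambda+r_2+8$. For $t\le T$, $\varphi_1$ equals $1$ on $B_{5\rho/4}$ and vanishes outside $B_{2\rho}$. For $t\le1$, $\varphi_2$ vanishes on $B_{r_1}$ and equals $\varphi_1$ outside $B_{r_1+2}$. By \eqref{gauge} and \eqref{operators}, the terms of $(\p_t+\Delta)\varphi_i$ that contain $\zeta'$ have a nonnegative sum. Therefore
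\[
-\kappa_i\varphi_i\le(\p_t+\Delta)\varphi_i\le\kappa_i,
\]
with $\kappa_1=c/\sqrt{tT}$ on $[1,T]$ and $\kappa_2=c/\sqrt t$ on $(0,1]$. The integrals of the $\kappa_i$ over these intervals are bounded.

By Lemma \ref{negative} there is a constant $C_1$ such that $J_i=C_1+\int R\varphi_i$ dominates $\int|R|\varphi_i+\int_{\supp\varphi_i}R_-$. Then \eqref{evolR} gives
\[
J_i'\geq2\int|\Ric|^2\varphi_i-(\sup|R|+\kappa_i)J_i .
\]
We integrate backwards, using $J_1$ on $[1,T]$ and $J_2$ on $(0,1]$, and noting that $J_2(1)\le CJ_1(1)$. With $\varphi$ equal to $\varphi_1$ or $\varphi_2$ accordingly, we obtain
\[
\frac1t\int_{t/2}^t\int\big(|R|+t|\Ric|^2\big)\varphi\le C\exp\Big(\int_t^T\sup|R|\Big)\cE(2\rho,T).
\]
Interior estimates, first for $\Ric$ and then for $R$, give
\[
\Theta(z,t)\le ct^{-\frac n2-1}\int_{t/2}^t\int_{B_{2\sqrt t}(z)}\big(|R|+t|\Ric|^2\big).
\]
For $z\in B_\rho\cap U_t$ we have $\varphi=1$ on the domain of this integral, except when $1\le t\le2$ and $z\in B_{r_2}$. In that case $\Theta\le c$. Integration in $z$ completes the proof.
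\end{proof}

\begin{pro}\label{limit}
The limit $m$ in \eqref{def:m} exists in $(-\infty,+\infty]$. If $m<\infty$, then
\begin{equation}\label{finite}
\sup_{t\geq1}\int|R|<\infty,\qquad\sup|\nabla^k\Rm|=o\big(t^{-\frac{n+2}4-\frac k2}\big)\quad\text{as }t\to\infty .
\end{equation}
Moreover, if $m<\infty$, then for fixed $\delta\in(0,1)$ and $\lambda\to\infty$,
\begin{equation}\label{concentration}
\Big|\int R\,\varphi(x/\lambda)\,dV_{g(\delta^2\lambda^2)}-2(n-1)\omega m\,\varphi(0)\Big|\le C\delta+o(1),
\end{equation}
uniformly over compactly supported $1$-Lipschitz functions $\varphi$ with $|\varphi|\le1$.
\end{pro}
\begin{proof}
By Lemma \ref{negative} there is $C_1$ such that $\mu(t)=C_1+\int R\geq1+\int|R|$ for $t\geq1$. Unless $\mu(t)\to\infty$, there are $t_j\to\infty$ with $\mu(t_j)\le C$, and we assume this. Letting $\rho\to\infty$ in Lemma \ref{backward} shows that $\int(|R|+|\Ric|^2)$ is locally bounded for $t\geq1$. So \eqref{evolR} holds with $\varphi=1$, in integrated form.

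Lemma \ref{backward} with $T=t$ gives $\sup|R|\le Ct^{-n/2}\mu$. Hence $\mu'\geq-Ct^{-n/2}\mu^2$, and
\[
\frac1{\mu(t)}\geq\frac1{\mu(t_j)}-Ct^{1-\frac n2}\qquad(t\le t_j).
\]
Thus $\mu$ is bounded, and $\int_1^\infty\int R^2<\infty$. By \eqref{evolR}, $\int_1^\infty\int|\Ric|^2<\infty$ and $\mu$ converges.

Interior estimates now give $\sup|\nabla^k\Ric|=o(t^{-\frac{n+2}4-\frac k2})$. Therefore
\[
\big|\p_t|\Rm|\big|\le c|\nabla^2\Ric|+c|\Ric||\Rm|=o(t^{-\frac{n+2}4-1}).
\]
Integrating from $t=\infty$ proves \eqref{finite} for $k=0$. Interior estimates give the remaining cases.

Finally, let $\tilde\varphi$ be the mollification of $\varphi$ at scale $\delta$. Then $|\tilde\varphi-\varphi|\le\delta$ and
\[
|(\p_t+\Delta)\tilde\varphi(x/\lambda)|\le\frac c{\delta\lambda^2}+\frac c{\lambda\sqrt t}.
\]
By \eqref{evolR}, between a fixed time $t_1\geq1$ and the time $\delta^2\lambda^2$ the integral $\int R\tilde\varphi(x/\lambda)$ changes by at most $C\delta+c\int_{t_1}^\infty\int|\Ric|^2$. At time $t_1$ it equals $\tilde\varphi(0)\int R+o(1)$. Since $t_1$ is arbitrary, \eqref{concentration} follows.
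\end{proof}

\section{The isoperimetric deficit along the flow}\label{sec:deficit}
In this section $\delta>0$ is small, $\lambda$ is large depending on $\delta$, $a\in\R^n$, and
\[
T=\delta^2\lambda^2.
\]
The constants $C$ do not depend on $\delta$, $\lambda$ or $a$. Terms $o(\cdot)$ refer to $\lambda\to\infty$ with $\delta$ fixed, and are uniform in $a$.

Let $y$ be normal coordinates of $g(T)$ centered at the point $x_T=a$. By Lemma \ref{flat} they are defined for $|y|<10\lambda$, and can be chosen so that $y=x_T-a+o(\lambda)$. The Jacobi equation gives
\begin{equation}\label{normal}
\lambda^k|\p_y^k(g(T)-g_E)|\le c\eta\quad(k\le2),\qquad\eta:=\max_{k\le2}\lambda^{2+k}\sup|\nabla^k\Rm_{g(T)}|=o(1).
\end{equation}
We put $\cD=\{|y|<3\lambda\}$ and
\[
E=\cE(2|a|+8\lambda,T)+\eta^2\lambda^{n-2}.
\]
For $|b|\le5\lambda$ and $\lambda/2\le r\le2\lambda$ we define
\[
u=\frac{|y-b|^2}{2r},\qquad\cM(b,r)=\frac1{4r}\int\big(r^2-|y-b|^2\big)_+R\,dV_{g(T)} .
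\]
We call $u$ a \emph{test function}. Neither $\cD$ nor $u$ depends on $t$.

We first treat the metric $g(T)$. We use the following theorem of Fusco and Julin \cite[Theorem 1.1]{FJ}. If $\Omega\subset\R^n$ has the volume of the unit ball and perimeter $\omega+D$, then for some $b$
\begin{equation}\label{FJ}
|\Omega\triangle B_1(b)|^2+\int_{\p\Omega}\Big|\nu-\frac{y-b}{|y-b|}\Big|^2\le cD.
\end{equation}
Here and below, boundary integrals are taken over the reduced boundary.

\begin{lm}\label{expansion}
If $\gamma_0=\gamma_0(n)>0$ is small, the following holds for $g(T)$. Let $\Omega\subset\cD$ be a region whose Euclidean volume in the chart $y$ is $\frac\omega nr^n$, with $\lambda/2\le r\le2\lambda$. Then there is $b$ with $|b|\le5\lambda$ such that
\begin{align*}
|\p\Omega|-\gamma_0\int_{\p\Omega}|\nu-\nabla u|^2\geq{}& A_E(|\Omega|)-\cM(b,r)-c\eta^2\lambda^{n-1}\\
&+\gamma_0\lambda^{-n-1}\big|\Omega\triangle\{|y-b|<r\}\big|^2 .
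\end{align*}
For $\Omega=\{|y|<r\}$ we have $|\p\Omega|=A_E(|\Omega|)-\cM(0,r)+O(\eta^2\lambda^{n-1})$.
\end{lm}
\begin{proof}
Rescale so that $r=1$. In this proof integrals are Euclidean, $\bar\nu$ is the Euclidean normal, and $\omega+D$ is the Euclidean perimeter of $\Omega$. Choose $b$ as in \eqref{FJ}. If $B=B_1(b)$ does not meet $\Omega$, then $D$ is bounded below and $b=0$ serves as well. So we may assume $|b|\le5\lambda$.

Put $X=y-b$ and $N=X/|X|$. As $\Omega$ and $B$ have the same volume,
\[
(n-1)\int_{\Omega\triangle B}\big|1-|X|^{-1}\big|=\int_B\dv N-\int_\Omega\dv N\le\frac12\int_{\p\Omega}|\bar\nu-N|^2\le cD .
\]
The divergence of $(|X|-1)^2N$ has integral zero over $B$, and it is bounded by $c|1-|X|^{-1}|$ on $\Omega\cup B$. Since $1=\langle N,\bar\nu\rangle+\frac12|\bar\nu-N|^2$, we get $\int_{\p\Omega}(|X|-1)^2\le cD$. Hence
\begin{equation}\label{tilt}
\int_{\p\Omega}|\bar\nu-X|^2\le cD .
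\end{equation}

Write $g(T)=g_E+k$. By \eqref{normal},
\[
|\p\Omega|=\omega+D+\frac12\int_{\p\Omega}\big(\tr k-k(\bar\nu,\bar\nu)\big)+O\big(\eta^2(1+D)\big).
\]
The integrand equals $\langle(\tr k)X-kX,\bar\nu\rangle+O(\eta|\bar\nu-X|)$. By the divergence theorem, the fluxes of $(\tr k)X-kX$ through $\p\Omega$ and $\p B$ differ by $O(\eta\sqrt D)$. Also,
\[
A_E(|\Omega|)=\omega+\frac{n-1}2\int_B\tr k+O(\eta\sqrt D+\eta^2).
\]
Let $\cL k=\p_i\p_jk_{ij}-\p_j\p_jk_{ii}$, so that $R=\cL k+O(\eta^2)$. Two integrations by parts give
\[
\int_{\p B}\big(\tr k-k(X,X)\big)-(n-1)\int_B\tr k=-\frac12\int_B(1-|X|^2)\,\cL k .
\]
Combining these formulas, we find
\[
|\p\Omega|-A_E(|\Omega|)=D-\cM(b,1)+O\big(\eta\sqrt D+\eta D+\eta^2\big).
\]
By \eqref{tilt}, the $g(T)$-integral of $|\nu-\nabla u|^2$ over $\p\Omega$ is at most $c(D+\eta^2)$. Young's inequality and \eqref{FJ} give the first claim. The second is the case $D=0$.
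\end{proof}

We now let the time vary. Nothing is known about the curvature of the fill-in for small $t$, so we disregard that part by means of a weight. Fix a smooth function $0\le w\le1$, independent of $t$, which vanishes on $\{|x_1|\le r_2+2\}$ and equals $1$ outside $Z=\{|x_1|< r_2+3\}$. For a fixed region $\Omega\subset\cD$ and a test function $u$, set
\[
P(t)=\int_{\p\Omega}w,\qquad W(t)=\int_\Omega w,\qquad e(t)=\int_{\p\Omega}w|\nu-\nabla u|^2,
\]
all computed with $g(t)$.

We write $\theta$ for any factor of the form $C(T/t)^{c\varepsilon}$. By \eqref{gauge}, lengths, areas, volumes and norms of tensors at any two times in $[t,T]$ agree up to such a factor. In particular $|\nabla u|\le c(T/t)^{c\varepsilon}$ on $\cD$. We set
\[
\gamma(t)=\gamma_0(t/T)^{1/8},
\]
and take $\gamma_0(n)$ so small that
\begin{equation}\label{elliptic}
\gamma|\nu-\nabla u|^2\le\tfrac12\quad\text{on }\cD,\text{ for all unit vectors $\nu$ and all }t\le T.
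\end{equation}
By \eqref{gauge}, the $\sqrt t$-neighborhood of $x_t(\cD\cap\supp w)$ lies in $B_{|a|+4\lambda}\cap U_t$. So by Lemma \ref{backward} the integral of $\Theta(\cdot,t)$ over this neighborhood is at most $\theta E$. In particular,
\begin{equation}\label{bulk}
\int_{\cD\cap\supp w}\big(|R|+t|\Ric|^2+t^2|\nabla\Ric|^2\big)\le\theta E .
\end{equation}
Since $W'=-\int_\Omega wR$, it follows that
\begin{equation}\label{volume}
|W'|\le\theta E,\qquad|W(t)-W(T)|\le CTE .
\end{equation}

The following is the key estimate.

\begin{lm}\label{key}
Suppose that at some time $t\le T$
\begin{equation}\label{density}
\int_{\p\Omega\cap B_{\sqrt t}(z)}w\le\theta\,t^{\frac{n-1}2}\qquad\text{for all }z .
\end{equation}
Then at this time, for every test function,
\[
|P'|+\gamma|e'|+T^{-1/2}|W'|\le\gamma'e+CE\,T^{1/4}t^{-3/4}.
\]
\end{lm}
The integral of the last term over $(0,T)$ is $4CE\delta\lambda$.

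\begin{proof}
At $p\in\p\Omega$, the quantity $|R|+t|\Ric|^2$ is bounded by the average of $\Theta(\cdot,t)$ over $B_{\sqrt t}(x_t(p))$. By Fubini's theorem and \eqref{density},
\begin{equation}\label{trace}
\int_{\p\Omega}w\big(|R|+t|\Ric|^2\big)\le\theta Et^{-1/2},\qquad
\int_{\p\Omega}w|\Ric||\nu-\nabla u|\le\theta t^{-3/4}\sqrt{Ee},
\end{equation}
where the second bound follows from the first by the Cauchy--Schwarz inequality.

Let $G=\Ric-\frac12Rg$. The area element evolves at the rate $\Ric(\nu,\nu)-R$, so
\[
P'=\int_{\p\Omega}w\Big(G(\nabla u,\nu)+G(\nu-\nabla u,\nu)-\frac R2\Big).
\]
The last two terms are covered by \eqref{trace}. Put $Y=\nabla^2u-g(t)/r$. Since $\dv G=0$,
\begin{equation}\label{Pohozaev}
\int_{\p\Omega}wG(\nabla u,\nu)=\int_\Omega\Big(w\langle G,Y\rangle-\frac{n-2}{2r}wR+G(\nabla u,\nabla w)\Big).
\end{equation}
We estimate the three terms on the right, taking $L^2$ norms over $\cD\cap\supp w$.

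By \eqref{normal}, $\|Y(T)\|\le c\eta\lambda^{\frac n2-1}\le c\sqrt E$. Moreover $\p_tY=\nabla\Ric*\nabla u+2\Ric/r$. Hence \eqref{bulk} gives
\[
\|Y(t)\|\le\theta\sqrt E\Big(1+\int_t^T\Big(\frac1s+\frac1{\lambda\sqrt s}\Big)ds\Big)\le\theta\sqrt E ,
\]
where the logarithm has been absorbed into $\theta$. As $\|\Ric\|\le\theta\sqrt{E/t}$, the first term of \eqref{Pohozaev} is bounded by $\theta Et^{-1/2}$. The second is bounded by $\theta E/\lambda\le\theta Et^{-1/2}$.

For the third, note that $|\nabla w|$ and the volume of $Z$ are at most $C\max\{t,1/t\}^{c\varepsilon}$. For $t\le1$ this term is bounded by $\theta\|\Ric\|$. For $t\geq1$ it is bounded by $\theta t^{-1+c\varepsilon}$, by \eqref{gauge}. Both are at most $\theta Et^{-1/2}$. We have shown that
\[
|P'|\le\theta Et^{-1/2}+\theta t^{-3/4}\sqrt{Ee}.
\]

The one-form $\nu^\flat$ satisfies $\p_t\nu^\flat=-\Ric(\nu,\nu)\nu^\flat$, and $du$ is fixed. Hence the time derivative of $|\nu^\flat-du|^2dA$ is bounded by $\theta|\Ric||\nu-\nabla u|\,dA$. By \eqref{trace}, $|e'|\le\theta t^{-3/4}\sqrt{Ee}$. Finally $\gamma'=\gamma/(8t)$, so Young's inequality gives
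\[
\theta t^{-3/4}\sqrt{Ee}\le\gamma'e+c\,\theta^2Et^{-1/2}(T/t)^{1/8}.
\]
Together with \eqref{volume}, this proves the lemma once $\varepsilon(n)$ is small enough.
\end{proof}

Let $A_L(V)$ be the least perimeter of a region of volume $V$ in $B_L\subset M$. Running Lemma \ref{key} backwards in time produces competitors. This does not require $m<\infty$.

\begin{pro}\label{upper}
Let $a=0$ and $V=\frac\omega n\lambda^n$. There is $r=(1+o(1))\lambda$ such that
\[
A_{3\lambda}(V)\le A_E(V)-\cM(0,r)+C\eta^2\lambda^{n-1}+CE\delta\lambda .
\]
\end{pro}
\begin{proof}
For $|r-\lambda|\le\delta\lambda$, let $\Omega_r=\{|y|<r\}$ and $u=|y|^2/(2r)$. By the Gauss lemma, $e(T)=0$. A coordinate ball of radius $\sqrt t$ at time $t$ has $g(T)$-diameter at most $\theta\sqrt t$, so \eqref{density} holds for all $t\le T$. By Lemma \ref{key}, $(P+\gamma e)'\geq-CET^{1/4}t^{-3/4}$. Therefore, for all $s<1$,
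\begin{equation}\label{back}
P(s)\le|\p\Omega_r|_{g(T)}+CE\delta\lambda .
\end{equation}

The set $x_s(\Omega_r)$ lies between $B_{\lambda/2}$ and $B_{2\lambda}$, so its boundary encloses a region $\Omega_{r,s}$ in $M$. Recall that $g_s\to\hat g$ uniformly. So up to factors which tend to $1$ as $s\to0$, this region has perimeter $P(s)$ and volume
\[
W(s)+O(1)=|\Omega_r|_{g(T)}+O(TE).
\]
Here we used \eqref{volume} and $|Z|_{g(T)}\le CT$. Now $E\le1+C\eta\lambda^{n-2}$, so $TE=o(\lambda^n)$. The volume of $\Omega_{r,s}$ is continuous in $r$. Hence for small $s$ we can choose $r=(1+o(1))\lambda$ with $|\Omega_{r,s}|=V$.

Let $s\to0$ along a sequence for which $r$ converges. In the limit $|\Omega_r|_{g(T)}=V+O(TE)$, and thus $A_E(|\Omega_r|_{g(T)})=A_E(V)+O(E\delta^2\lambda)$. The claim follows from \eqref{back} and Lemma \ref{expansion}.
\end{proof}

To run the lemma forwards we must enforce \eqref{density}. We do this by deleting the parts of a region where its boundary is too dense.

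\begin{pro}\label{twosided}
Suppose that $m<\infty$. Then, as $V\to\infty$,
\begin{equation}\label{up}
A_{3\lambda}(V)\le A_E(V)-\frac{n-1}2\omega m\lambda+o(\lambda).
\end{equation}
Every sequence of regions $\Omega\subset B_{(1+o(1))\lambda}(a)\subset M$ with volumes $V\to\infty$, and with arbitrary centers $a$, satisfies
\begin{equation}\label{low}
|\p\Omega|\geq A_E(V)-\frac{n-1}2\omega m\lambda\Big(1-\frac{|a|^2}{\lambda^2}\Big)_+-o(\lambda).
\end{equation}
\end{pro}
\begin{proof}
It suffices to prove both inequalities with an error $C\delta\lambda$, for each small $\delta$ and all large $\lambda$. By \eqref{finite}, $\eta^2\lambda^{n-2}=o(1)$ and $E\le C$. By \eqref{finite} and \eqref{concentration},
\begin{equation}\label{Mvalue}
\cM(b,r)=\frac{n-1}2\omega m\lambda\Big(1-\frac{|a|^2}{\lambda^2}\Big)_++O(\delta\lambda)\qquad\text{if }|b|+|r-\lambda|\le C\delta\lambda .
\end{equation}
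So \eqref{up} follows from Proposition \ref{upper}. For \eqref{low} we may assume $|\p\Omega|\le A_E(V)+C\lambda$.

\textbf{Step 1.} We carry $\Omega$ to time $T$. Let $s=2^{-j}T$ and $\Omega_0=x_s^{-1}(\Omega\setminus B_{r_0})$. Then $\Omega_0\subset\{|y|<(1+\delta)\lambda\}$. If $j$ is large, $\Omega_0$ satisfies $P(s)\le|\p\Omega|+C$ and $|W(s)-V|\le C$. Consider
\[
F=P-\gamma e-T^{-1/2}W .
\]
At each of the times $t=s,2s,\dots,T/2$ we modify the current region as follows. As long as there is a ball $B_{\sqrt t}(z)$ in which its boundary has weighted area greater than $\Lambda t^{\frac{n-1}2}$, we delete this ball from the region. Here $\Lambda=\Lambda(n)$ is large.

Each deletion lowers $P(t)$ by at least $t^{\frac{n-1}2}$, so the process stops. By \eqref{elliptic}, the integrand of $P-\gamma e$ lies between $w/2$ and $w$. Hence, for every test function, a deletion increases $F$ by at most
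\[
-\tfrac12\Lambda t^{\frac{n-1}2}+ct^{\frac{n-1}2}+cT^{-1/2}t^{\frac n2}\le0 .
\]
When the process has stopped, \eqref{gauge} shows that \eqref{density} holds throughout $[t,2t]$. On this interval Lemma \ref{key} gives $F'\le CT^{1/4}t^{-3/4}$.

We arrive at time $T$ with a subset of $\Omega_0$ which does not depend on the test function. We delete $Z$ from it and call the result $\Omega'$. The $g(T)$-volume and perimeter of $Z$ are at most $CT^{c\varepsilon}\le C\delta\lambda$. So for every test function, with the left side computed in $g(T)$,
\begin{equation}\label{forward}
|\p\Omega'|-\gamma_0\int_{\p\Omega'}|\nu-\nabla u|^2+\frac{\big|V-|\Omega'|\big|}{\delta\lambda}\le|\p\Omega|+C\delta\lambda .
\end{equation}
We could insert the absolute value because $|\Omega'|\le V+CT$, by \eqref{volume} for $\Omega_0$.

\textbf{Step 2.} We apply Lemma \ref{expansion} to $\Omega'$. By \eqref{elliptic} and \eqref{forward}, $|V-|\Omega'||\le C\delta\lambda^n$. So the radius $r$ in that lemma satisfies $|r-\lambda|\le C\delta\lambda$. For small $\delta$ we also have
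\[
A_E(|\Omega'|)+\frac{\big|V-|\Omega'|\big|}{\delta\lambda}\geq A_E(V).
\]
Thus for some $b$,
\[
|\p\Omega|\geq A_E(V)-\cM(b,r)-C\delta\lambda+\gamma_0\lambda^{-n-1}\big|\Omega'\triangle\{|y-b|<r\}\big|^2 .
\]
Since $\cM(b,r)=O(\lambda)$, the symmetric difference has volume $O(\lambda^{\frac n2+1})=o(\lambda^n)$. As $\Omega'\subset\{|y|<(1+\delta)\lambda\}$, this forces $|b|\le C\delta\lambda$. Now \eqref{low} follows from \eqref{Mvalue}.
\end{proof}

\section{Entropy and finiteness of the mass}\label{sec:finite}
The aim of this section is to prove that $m_{iso}(M,g)<\infty$ implies $m<\infty$. We start by expressing $m_{iso}$ through the profile; compare \cite[Proposition 37]{JL} and \cite{JLU}.

\begin{lm}\label{profile}
We have $A(V)\le A_E(V)$ and
\[
m_{iso}(M,g)=\limsup_{V\to\infty}\frac{2\,(A_E(V)-A(V))}{(n-1)\omega\lambda}.
\]
\end{lm}
\begin{proof}
Balls of volume $V$ moving to infinity give $A\le A_E$. Deleting $B_{\sqrt\lambda}$ from a region and using the Euclidean isoperimetric inequality gives $A(V)/A_E(V)\to1$. At fixed volume, $m_{iso}(\Omega)$ is decreasing in $|\p\Omega|$. So its supremum over regions of volume $V$ is $1+o(1)$ times the quotient in the statement. This proves ``$\le$''.

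Conversely, let $\Omega_j$ be regions with $|\p\Omega_j|\le A(|\Omega_j|)+1$ whose volumes realize the upper limit. For fixed $\rho$, passing to $\Omega_j\cup B_\rho$ does not lower the volume, and raises the perimeter by a bounded amount. Hence $m_{iso}(\Omega_j\cup B_\rho)\geq(1-o(1))m_{iso}(\Omega_j)-o(1)$. A diagonal choice of $\rho$ and $j$ gives an exhaustion which proves ``$\geq$''.
\end{proof}

In the next two lemmas $\tau$ denotes a scale parameter, as in \cite{Perelman}.

\begin{lm}\label{LSI}
Suppose that $m_{iso}(M,g)<\infty$. Let $t_0$ be large, let $s\in(0,1)$ be small depending on $t_0$, and put $\tau=t_0-s$. With respect to $g(s)$, every compactly supported Lipschitz function $u$ with $\int u^2\le1$ satisfies
\[
\int\Big(4\tau|\nabla u|^2-u^2\log u^2-\big(n+\tfrac n2\log4\pi\tau\big)u^2\Big)\geq-C\tau^{1-\frac n2}.
\]
\end{lm}
\begin{proof}
We may assume $\int u^2=1$, since $-\kappa\log\kappa\geq0$ for $\kappa\le1$. By Lemma \ref{profile}, $A(V)\geq A_E(V)-C\lambda$ for large $V$. Deleting $B_{r_0}$ shows that the profile of $\hat g$ obeys a bound of the same form. It is also at least $(1-c\varepsilon)A_E(V)$ for all $V$. Hence, for small $s$, the profile of $\tau^{-1}g(s)$ is at least $\sqrt{\beta(\lambda)}\,A_E(V)$ for all $V$, where
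\[
\beta(\lambda)=\max\{\tfrac12,\,1-\alpha-\alpha\lambda^{2-n}\},\qquad\alpha=C\tau^{1-\frac n2}.
\]
By Schwarz symmetrization, it suffices to show that for all $L\geq1$
\[
\mu:=\inf\int_{\R^n}\big(4\beta(|x|)|\nabla u|^2-u^2\log u^2\big)dx\geq n+\tfrac n2\log4\pi-c\alpha .
\]
The infimum is over radial $u\in H^1_0(B_L)$ with $\int u^2=1$.

A fixed trial function gives $\mu\le c$. The Euclidean logarithmic Sobolev inequality and Rellich's theorem then show that $|\mu|\le c$, and that there is a minimizer $u\geq0$ with $\int|\nabla u|^2\le c$. It solves
\[
-4\dv(\beta\nabla u)=u\log u^2+\mu u .
\]
The right side has subcritical growth, so Moser iteration gives $u\le c$. Integrating the equation over centered balls gives $|\nabla u|\le c|x|$. Consequently
\[
\int(1-\beta)|\nabla u|^2\le\alpha\int(1+|x|^{2-n})|\nabla u|^2\le c\alpha .
\]
The sharp Euclidean logarithmic Sobolev inequality now gives the claim.
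\end{proof}

\begin{lm}\label{curvature}
If $m_{iso}(M,g)<\infty$, then $\sup|\nabla^k\Rm|\le C_kt^{-\frac{n+2}4-\frac k2}$ for $t\geq1$.
\end{lm}
\begin{proof}
\textbf{Step 1.} We bound the production of entropy. Let $t_0$ be large and $\tau=t_0-t$. Let $H=(4\pi\tau)^{-n/2}e^{-f}$ be the conjugate heat kernel based at any point at time $t_0$. Put
\[
v=\big(\tau(2\Delta f-|\nabla f|^2+R)+f-n\big)H,\qquad S=\Ric+\nabla^2f-\frac{g(t)}{2\tau}.
\]
Perelman \cite[\S9]{Perelman} proved that
\[
v\le0,\qquad(-\p_t-\Delta+R)v=-2\tau|S|^2H .
\]
See \cite{CTY} for complete flows whose curvature is bounded with all derivatives, as ours is on $[s,t_0]$. We take $s$ as in Lemma \ref{LSI}.

Let $0\le\chi\le1$ be a smooth function of compact support which vanishes on $B_{r_1}$ at time $s$. Let $\varphi$ be the bounded solution of the heat equation with $\varphi(s)=\chi^2$. By the maximum principle, the nonnegative function $-v$ dominates the Duhamel integral of its source. Hence
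\begin{equation}\label{Duhamel}
\int_{t_0/4}^{3t_0/4}\int2\tau|S|^2H\varphi\le-\int v\chi^2\,dV_{g(s)} .
\end{equation}
With $u=\chi\sqrt H$, an integration by parts at time $s$ gives
\begin{align*}
\int v\chi^2={}&\int\Big(4\tau|\nabla u|^2-u^2\log u^2-\big(n+\tfrac n2\log4\pi\tau\big)u^2\Big)\\
&+\int\big(\tau R\chi^2-4\tau|\nabla\chi|^2+\chi^2\log\chi^2\big)H .
\end{align*}
Now let $\chi$ increase, by means of dilated cut-offs, to a fixed function of $x$ which equals $1$ outside $B_{r_1+1}$. By Lemmas \ref{LSI} and \ref{negative}, the right side of \eqref{Duhamel} is in the limit at most
\[
Ct_0^{1-\frac n2}+Ct_0\int(1+|x|^2)^{-q/2}H\,dV_{g(s)} .
\]

By \eqref{operators}, $e^{Ct}(1+|x|^2)^{-q/2}$ is a supersolution of the heat equation. So the solution with data $(1+|x|^2)^{-q/2}$ at time $s$ is at most $C\psi\le Ct^{-n/2}$ for $t\geq1$. Its value at the base point is the last integral, which is therefore at most $Ct_0^{-n/2}$. For the same reason, in the limit $1-\varphi\le Ct^{-n/2}\le\frac12$ for $t\geq t_0/4$. We conclude that
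\begin{equation}\label{soliton}
\int_{t_0/4}^{3t_0/4}\int\tau|S|^2H\le Ct_0^{1-\frac n2}.
\end{equation}

\textbf{Step 2.} We use differences of potentials as almost linear functions, as in \cite{Bamler2}. Rescale the flow so that $t_0$ becomes $1$. The left side of \eqref{soliton} is unchanged. Fix $z\in\R^n$ and let $Q=B_1(z)\times[\frac14,\frac34]$. Let $f_0,f_1,\dots,f_n$ belong to the kernels based at $z,z+e_1,\dots,z+e_n$.

By Lemma \ref{flat}, as $t_0\to\infty$ these kernels converge smoothly on $Q$ to the Euclidean ones, uniformly in $z$. So they are bounded below on $Q$, and the gradients of $\xi_i=f_i-f_0$ are smoothly close to the frame $-e_i/(2\tau)$. Since $\nabla^2\xi_i=S_i-S_0$, \eqref{soliton} gives
\[
\iint_Q|\nabla^2\xi_i|^2\le Ct_0^{1-\frac n2}.
\]
By the Ricci identity, $\Rm=\sum_iA_i*\nabla(\nabla^2\xi_i)$ with tensors $A_i$ bounded in $C^1$. Let $\zeta$ be a cut-off function in $Q$. Integrating by parts,
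\[
\iint\zeta^4|\Rm|^2\le c\sum_i\iint|\nabla^2\xi_i|\big(\zeta^4|\nabla\Rm|+\zeta^2|\Rm|\big).
\]
The energy inequality for the equation of $\Rm$ gives $\iint\zeta^8|\nabla\Rm|^2\le c\iint\zeta^4|\Rm|^2$. Hence $\iint\zeta^4|\Rm|^2\le Ct_0^{1-n/2}$. Interior estimates yield $|\nabla^k\Rm|(z,\frac12)\le C_kt_0^{(2-n)/4}$. Scaling back proves the lemma.
\end{proof}

The following criterion will be used twice.

\begin{lm}\label{absorb}
Suppose that $\int_1^\infty\sup|R|\,dt<\infty$. Suppose also that for every small $\delta$ and all large $\lambda$,
\begin{equation}\label{hole}
\cE(\lambda/2,\delta^2\lambda^2)\le C_\delta+C\delta\,\cE(8\lambda,\delta^2\lambda^2),
\end{equation}
with $C$ independent of $\delta$. Then $m<\infty$.
\end{lm}
\begin{proof}
By the first hypothesis and Lemma \ref{backward}, $\cE(\rho,t)\le C\cE(2\rho,T)$ whenever $1\le t\le T$ and $\rho\geq L_0\sqrt T$. So for small $\delta$ the function $\Phi(\lambda)=\cE(\lambda/2,\delta^2\lambda^2)$ satisfies
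\[
\Phi(\lambda)\le C_\delta+C\delta\,\Phi(32\lambda).
\]
Fix $\delta$ with $C\delta<32^{-n}$. Since $\Phi(\lambda)\le C\lambda^n$, iteration shows that $\Phi(\lambda)\le2C_\delta$ for large $\lambda$. For each $t\geq1$ we then have $\cE(\lambda/4,t)\le C\Phi(\lambda)\le CC_\delta$ for all large $\lambda$. Thus $\int|R|$ is bounded for $t\geq1$.
\end{proof}

\begin{pro}\label{finitemass}
If $m_{iso}(M,g)<\infty$, then $m<\infty$.
\end{pro}
\begin{proof}
By Lemma \ref{curvature}, $\sup|R|$ is integrable on $[1,\infty)$, and $\eta^2\lambda^{n-2}\le C_\delta$ in the notation of Section \ref{sec:deficit}. By Lemma \ref{profile}, $A_{3\lambda}(V)\geq A_E(V)-C\lambda$. So Proposition \ref{upper} gives
\[
\cM(0,r)\le C_\delta\lambda+C\delta\lambda\,\cE(8\lambda,T).
\]
Since $\int R_-\le C$, we also have $\cM(0,r)\geq\frac\lambda8\cE(\lambda/2,T)-C\lambda$. This is \eqref{hole}, and Lemma \ref{absorb} applies.
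\end{proof}

\section{Proofs of Theorems \ref{mainthm}, \ref{thm:mass} and \ref{thm:ADM}}\label{sec:proof}
For large $V$ and $L\geq3\lambda$, the infimum $A_L(V)$ is attained, by compactness and lower semicontinuity of the perimeter. We first check that the minimizers are nearly round. The argument is the usual one, except that the volume has to be adjusted without a first variation formula.

\begin{lm}\label{round}
Let $V\to\infty$ and $L\geq3\lambda$, and let $\Omega$ attain $A_L(V)$. Then there are $a\in\R^n$ with
\[
B_{(1-o(1))\lambda}(a)\subset\Omega\subset B_{(1+o(1))\lambda}(a).
\]
\end{lm}
\begin{proof}
Comparison with a centered ball gives $|\p\Omega|\le(1+o(1))A_E(V)$. Applying \eqref{FJ} to $\Omega\setminus B_{\sqrt\lambda}$, we find $a$ with $|\Omega\triangle B_\lambda(a)|=o(V)$. In particular $|a|+\lambda\le L+o(\lambda)$. The metric $g$ is bi-Lipschitz to a smooth metric which is Euclidean near infinity. So there is $c_0=c_0(M,g)>0$ with $|\p\Omega'|\geq2c_0|\Omega'|^{1-1/n}$ for all regions $\Omega'$.

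Let $\Omega'\subset B_L$ satisfy $|\Omega'\triangle B_\lambda(a)|=o(V)$, and let $0<v=o(V)$. We claim that the volume of $\Omega'$ can be changed by $\pm v$ within $B_L$, while raising the perimeter by at most $c_0v^{1-1/n}$. Fix a small $\kappa>0$, and consider the balls $B\subset B_L\setminus B_{\sqrt\lambda}$ of Euclidean volume $v/\kappa$. They form a connected family. By averaging, one of them lies almost entirely inside $\Omega'$ and another almost entirely outside. So there is one with $|B\setminus\Omega'|=v$. By the Euclidean isoperimetric inequality in $B$,
\[
|\p(\Omega'\cup B)|-|\p\Omega'|\le|\p B|-|\p(\Omega'\cap B)|\le\big(c\kappa^{1/n}+o(1)\big)v^{1-1/n}.
\]
To remove volume, choose $B$ with $|B\cap\Omega'|=v$ and use $\Omega'\setminus B$ in the same way. This proves the claim.

Now put $v(\rho)=|\Omega\setminus B_\rho(a)|$ for $\rho\geq\lambda$. For almost every $\rho$, the coarea formula gives
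\[
|\p(\Omega\cap B_\rho(a))|+|\p(\Omega\setminus B_\rho(a))|\le|\p\Omega|+C|v'|.
\]
By the claim and minimality, $|\p\Omega|\le|\p(\Omega\cap B_\rho(a))|+c_0v^{1-1/n}$. Hence $c_0v^{1-1/n}\le C|v'|$. Since $v(\lambda)=o(\lambda^n)$, the function $v$ vanishes at some $\rho=(1+o(1))\lambda$. The other inclusion is proved in the same way, with $v(\rho)=|B_\rho(a)\setminus\Omega|$ and the competitor $\Omega\cup B_\rho(a)$, for $\rho\le\min\{\lambda,L-|a|\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
The limit exists by Proposition \ref{limit}. If $m=\infty$, then $m_{iso}(M,g)=\infty$ by Proposition \ref{finitemass}.

Let $m<\infty$. By Lemma \ref{round}, \eqref{low} applies to the minimizers for $A_L(V)$, uniformly in $L\geq3\lambda$. Since $A=\inf_LA_L\le A_E$, \eqref{up} and \eqref{low} give
\begin{equation}\label{final}
A(V)=A_E(V)-\frac{n-1}2\omega\max\{m,0\}\lambda+o(\lambda).
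\end{equation}
By Lemma \ref{profile}, $m_{iso}(M,g)=\max\{m,0\}$. The curvature decay is \eqref{finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Theorem \ref{thm:mass}, $m=m_{iso}(M,g)\in(0,\infty)$, and the expansion of the profile is \eqref{final}.

Let $L\geq3\lambda$, let $\Omega$ attain $A_L(V)$, and take $a$ from Lemma \ref{round}. Since $|\p\Omega|\le A_{3\lambda}(V)$, \eqref{up} and \eqref{low} give
\[
m\big(1-|a|^2/\lambda^2\big)_+\geq m-o(1).
\]
Thus $a=o(\lambda)$, and $B_{(1-o(1))\lambda}\subset\Omega\subset B_{(1+o(1))\lambda}$ uniformly in $L$. In particular, for large $V$ we have $A_L(V)=A_{3\lambda}(V)$ for every $L\geq3\lambda$. So $A(V)$ is attained. Conversely, every isoperimetric region attains $A_L(V)$ for large $L$, and therefore satisfies the same inclusions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ADM}]
As in \cite{BG2}, we follow the mass integral along the Ricci--DeTurck flow. Let $\varphi=\exp(-\sqrt{1+|x|^2/\lambda^2})$. By \eqref{RDT},
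\[
\frac d{dt}\int|h|^2\varphi\,dx\le-\int|\p h|^2\varphi\,dx+\frac c{\lambda^2}\int|h|^2\varphi\,dx .
\]
At $t=0$ the decay assumption gives $\int|h|^2\varphi=o(\lambda^2)$. Hence
\begin{equation}\label{energy}
\sup_{t\le\lambda^2}\int_{B_{3\lambda}}|h|^2+\int_0^{\lambda^2}\int_{B_{3\lambda}}|\p h|^2=o(\lambda^2).
\end{equation}

Fix a small $\delta$ and let $T=\delta^2\lambda^2$. Put $\mu(t)=\int\chi_\lambda\,\cL h\,dx$, with $\cL$ as in the proof of Lemma \ref{expansion}. Then $\mu(t)\to2(n-1)\omega\,m(\lambda)$ as $t\to0$. Let $\Delta_E$ be the Euclidean Laplacian. Both $\p_th-\Delta_Eh$ and $R\sqrt{\det g_t}-\cL h$ have the form $\p\,O(|h||\p h|)+O(|\p h|^2)$. Integrating by parts and using \eqref{energy}, we get
\[
\mu(T)-2(n-1)\omega\,m(\lambda)=\int_0^T\int R\,\Delta_E\chi_\lambda\,dV\,dt+o(1).
\]
By Lemma \ref{backward}, the integral is bounded by $C\delta^2\cE(8\lambda,T)$.

At time $T$, \eqref{energy} and interior estimates give $|h|+\lambda|\p h|=o(\lambda^{1-n/2})$ on $B_{2\lambda}$. So $\mu(T)=\int\chi_\lambda R\,dV+o(1)$. Altogether,
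\begin{equation}\label{ADMflow}
\Big|\int\chi_\lambda R\,dV_{g(T)}-2(n-1)\omega\,m(\lambda)\Big|\le C\delta^2\cE(8\lambda,T)+o(1).
\end{equation}
If $m<\infty$, then \eqref{finite}, \eqref{concentration} and \eqref{ADMflow} show that $\limsup|m(\lambda)-m|\le C\delta$. Thus $m(\lambda)\to m$. Conversely, if $\limsup m(\lambda)<\infty$, then \eqref{ADMflow} and $\int R_-\le C$ give \eqref{hole}. By Lemma \ref{flat}, $\sup|R|=O(t^{-17/16})$. So Lemma \ref{absorb} gives $m<\infty$.
\end{proof}

\begin{re}\label{sharp}
Euclidean space shows that Theorem \ref{mainthm} fails for $m_{iso}=0$. It also fails for $m_{iso}=\infty$, even for smooth metrics with $R>0$. Consider
\[
g^{(k)}=\Big(1+\sum_{j\le k}\frac{3^j}2\big(\ell_j^2+|x-p_j|^2\big)^{\frac{2-n}2}\Big)^{\frac4{n-2}}g_E,\qquad\ell_j^{\,n-2}=6^j .
\]
For any points $p_j$, the limit $g^{(\infty)}$ is smooth and $C^0$-asymptotically flat, with $R>0$. The metric $g^{(k-1)}$ has mass less than $3^k/2$, whereas the metric formed with the $k$th summand alone has mass $3^k$. By Theorems \ref{mainthm} and \ref{thm:ADM}, the latter has the smaller profile near some large volume $V_k=\frac\omega n\lambda_k^n$. Choose $V_k$ and $p_k$ inductively, with each $p_k$ sufficiently far out. Then for $g^{(\infty)}$ and $k\geq2$, some region of volume $V_k$ near $p_k$ has less perimeter than any region of that volume in $B_{2\lambda_k}$.
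\end{re}

\begin{thebibliography}{99}
\bibitem{AFNP} G. Antonelli, M. Fogagnolo, S. Nardulli and M. Pozzetta, \emph{Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature}, arXiv:2403.15972.
\bibitem{ADM} R. Arnowitt, S. Deser and C. W. Misner, \emph{Coordinate invariance and energy expressions in general relativity}, Phys. Rev. 122 (1961).
\bibitem{Bamler} R. H. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).
\bibitem{Bamler2} R. H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem{Bartnik} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{BF} L. Benatti and M. Fogagnolo, \emph{An isoperimetric characterization of a new ADM-like mass for $C^0$-asymptotically flat manifolds}, arXiv:2608.27103.
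\bibitem{BFM} L. Benatti, M. Fogagnolo and L. Mazzieri, \emph{On the isoperimetric Riemannian Penrose inequality}, Comm. Pure Appl. Math. 78 (2025).
\bibitem{Bray} H. L. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, thesis, Stanford University, 1997.
\bibitem{BG1} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).
\bibitem{BG2} P. Burkhardt-Guim, \emph{ADM mass for $C^0$ metrics and distortion under Ricci--DeTurck flow}, J. Reine Angew. Math. 806 (2024).
\bibitem{BG3} P. Burkhardt-Guim, \emph{A continuous positive mass theorem for perturbations of Euclidean space}, arXiv:2609.25550.
\bibitem{CTY} A. Chau, L.-F. Tam and C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).
\bibitem{CESY} O. Chodosh, M. Eichmair, Y. Shi and H. Yu, \emph{Isoperimetry, scalar curvature, and mass in asymptotically flat Riemannian 3-manifolds}, Comm. Pure Appl. Math. 74 (2021).
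\bibitem{EK1} M. Eichmair and T. Koerber, \emph{Foliations of asymptotically flat manifolds by stable constant mean curvature spheres}, arXiv:2201.12081.
\bibitem{EK2} M. Eichmair and T. Koerber, \emph{Schoen's conjecture for limits of isoperimetric surfaces}, arXiv:2303.12200.
\bibitem{EM} M. Eichmair and J. Metzger, \emph{Unique isoperimetric foliations of asymptotically flat manifolds in all dimensions}, Invent. Math. 194 (2013).
\bibitem{FST} X.-Q. Fan, Y. Shi and L.-F. Tam, \emph{Large-sphere and small-sphere limits of the Brown--York mass}, Comm. Anal. Geom. 17 (2009).
\bibitem{FJ} N. Fusco and V. Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014).
\bibitem{Hamilton} R. S. Hamilton, \emph{An isoperimetric estimate for the Ricci flow on the two-sphere}, in: Modern methods in complex analysis, Ann. of Math. Stud. 137, 1995.
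\bibitem{Huisken} G. Huisken, \emph{An isoperimetric concept for mass and quasilocal mass}, Oberwolfach Rep. 3 (2006).
\bibitem{HY} G. Huisken and S.-T. Yau, \emph{Definition of center of mass for isolated physical systems and unique foliations by stable spheres with constant mean curvature}, Invent. Math. 124 (1996).
\bibitem{JL} J. L. Jauregui and D. A. Lee, \emph{Lower semicontinuity of mass under $C^0$ convergence and Huisken's isoperimetric mass}, J. Reine Angew. Math. 756 (2019).
\bibitem{JLU} J. L. Jauregui, D. A. Lee and R. Unger, \emph{A note on Huisken's isoperimetric mass}, arXiv:2408.08871.
\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).
\bibitem{Li} Y. Li, \emph{Ricci flow on asymptotically Euclidean manifolds}, Geom. Topol. 22 (2018).
\bibitem{MY} L. Mazurowski and X. Yao, \emph{A positive mass theorem for continuous metrics}, arXiv:2606.19123.
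\bibitem{Nerz} C. Nerz, \emph{Foliations by stable spheres with constant mean curvature for isolated systems without asymptotic symmetry}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{SSS} O. C. Schn\"urer, F. Schulze and M. Simon, \emph{Stability of Euclidean space under Ricci flow}, Comm. Anal. Geom. 16 (2008).
\bibitem{Simon} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).
\bibitem{Yu} H. Yu, \emph{Isoperimetry for asymptotically flat 3-manifolds with positive ADM mass}, Math. Ann. 385 (2023).
\end{thebibliography}

\end{document}
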